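\documentclass{amsart}
\usepackage{amssymb}
\def\C{\mathbf C}
\def\Z{\mathbf Z}
\def\F{\mathbf F}
\def\St{\operatorname{St}}
\def\Aut{\operatorname{Aut}}
\def\Out{\operatorname{Out}}
\def\ad{\operatorname{ad}}
\def\eps{\varepsilon}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Some finitely presented FAb groups without property $(\tau)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\bf 0. Introduction}

\medskip

A finitely generated group $\Gamma$ is {\bf FAb} if none of its finite index
subgroups maps onto $\Z$. It has {\bf property $(\tau)$} if its finite Schreier
graphs are expanders. That is, for a finite generating set $S$ there is $c>0$
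with
$$
\max_{g\in S}|gY\setminus Y|\ \geq\ c\,|Y|
$$
whenever $\Gamma$ acts transitively on a finite set $\Omega$, and
$Y\subset\Omega$ satisfies $|Y|\leq|\Omega|/2$. Kazhdan's property $(T)$ implies
$(\tau)$, and $(\tau)$ implies FAb (cf. \cite{L1}, Ch.~4). Lackenby asked whether
every \emph{finitely presented} FAb group has $(\tau)$; see the problem list in
\cite{Bu}, and \cite{La2} for the background in $3$-manifold topology.

For finitely generated groups the answer has long been known to be negative.
Grigorchuk's group is an infinite residually finite amenable torsion group, so it
is FAb without $(\tau)$. However, every finitely presented group mapping onto it
is large (cf. \cite{BGH}), and so is not FAb. The finitely presented simple
amenable group announced in \cite{OA} does not help either, since an infinite
simple group has $(\tau)$ vacuously. In the positive direction, Lackenby
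\cite{La1} showed that a finitely presented group is large if $(\tau)$ fails
along a suitable $p$-tower with rapid homology growth.

Here we answer the question in the negative. The starting point is Lubotzky's
treatment \cite{L2} of the rigid groups of Bass and Lubotzky \cite{BL}, whose
construction goes back to Platonov and Tavgen' \cite{PT}. These groups are fibre
products over an infinite finitely presented group with no finite quotients. The
kernel of the map to that group has infinite index, yet it fills out every finite
quotient, and this is exploited in \cite{L2} to prove FAb. We use the same
discrepancy to separate FAb, which depends only on the finite quotients, from
$(\tau)$, which also depends on word length in them. The proof has four
ingredients:

\begin{enumerate}
\item A finitely presented ring with an element $e$ which generates the unit
ideal in every finite quotient, but has rank one in arbitrarily large matrix
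quotients.

\item The Steinberg group of this ring, with one involution adjoined. (Groups of
elementary matrices over non-commutative rings were used by Kassabov \cite{Ka} to
construct expanders.) A four-term relation spreads commutativity among the
conjugates of the involution, in the manner of Baumslag's metabelian group
\cite{B2}. By (1), the process reaches all conjugates in any finite quotient.

\item Versions of the Rips construction, combined with the 1-2-3 theorem on fibre
products, as in the work of Bridson and Grunewald \cite{BG}.

\item Property $(T)$ for $\Aut(F_n)$, with the estimate of Kaluba, Kielak and
Nowak \cite{KKN}, and the outer space of Guirardel and Levitt \cite{GL}.
\end{enumerate}

The first two already answer the question. The last two turn the example into a
residually finite one. Altogether we prove:

\begin{thm*}
There are finitely presented groups which are FAb and do not have property
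$(\tau)$. Such a group can be chosen to satisfy any one of the following:
\begin{enumerate}
\item[(a)] all its finite dimensional complex representations have finite image;
\item[(b)] it is torsion-free and hyperbolic;
\item[(c)] it is residually finite.
\end{enumerate}
\end{thm*}

By (a), even super-rigidity in the sense of \cite{L2} does not imply $(\tau)$ for
finitely presented groups. For (c) we show that \emph{every} finitely presented
group is the quotient of a finitely presented residually finite group by a normal
subgroup with property $(T)$ (Proposition \ref{rips}). This is a residually
finite counterpart of a theorem of Ollivier and Wise \cite{OW}.

Two remarks are collected in \S5. One translates the theorem into a statement
about finite covers of closed manifolds. The other indicates what it leaves open.

\section{A small ideal which fills every finite quotient}

Rings are associative with $1$. Let $\Phi$ be the free group on $s,u,v$, and put
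$$
A=\F_2[\Phi]\big/\big(vsv^{-1}+s^2+s+1\big),\qquad e=usu^{-1}+s+1\in A .
$$
The ring $A$ is finitely presented, and it is additively spanned by the image
of $\Phi$.

\begin{lem}\label{nomodule}
Let $k$ be a field of characteristic $2$, and let $A$ act on a non-zero finite
dimensional $k$-vector space. Then $e$ does not act as zero.
\end{lem}

\begin{proof}
Let $\Sigma$ be the set of eigenvalues of $s$ in $\bar k$, and let
$q(x)=x^2+x+1$. Since $s$ is conjugate to $q(s)$, the map $q$ sends the finite
non-empty set $\Sigma$ onto itself, and is therefore injective on it. If $e$ acts
as zero, then $s$ is also conjugate to $s+1$, so $\Sigma+1=\Sigma$. This is
impossible, because $q(x+1)=q(x)$.
\end{proof}

Thus $A/AeA$ has no non-zero finite quotient. It plays the part of the group $D$
of \cite{L2}. We will use this in the following form.

\begin{cor}\label{dense}
Let $B$ be a finite quotient ring of $A$ and $\mathfrak r$ a proper right ideal
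of $B$. Then $\gamma e\notin\mathfrak r$ for some $\gamma\in\Phi$.
\end{cor}

\begin{proof}
The right ideal generated by the elements $\gamma e$ is $BeB$. As $e$ acts as
zero on $B/BeB$, Lemma \ref{nomodule} gives $BeB=B$.
\end{proof}

On the other hand:

\begin{lem}\label{models}
For every $m\geq1$ there is an epimorphism $A\to M_m(\F_2)$ which sends $e$ to a
matrix of rank one.
\end{lem}

\begin{proof}
Let $t$ be a nilpotent Jordan block of size $m$, and send $s$ to $1+t$. Then
$s^2+s+1=1+t(1+t)$, and $t(1+t)$ is nilpotent of rank $m-1$. So $s^2+s+1$ is
conjugate to $s$, and we let $v$ be a conjugating matrix. Both $s$ and $s+1=t$
have cyclic vectors. We can therefore choose $u$ so that $usu^{-1}$ and $s+1$ are
companion matrices in one and the same basis. They then differ only in the last
column, so $e$ has rank at most one. By Lemma \ref{nomodule} the rank is one.

If $\bar\F_2^{\,m}$ had a proper non-zero invariant subspace, then $e$ would be
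non-zero both on it and on the quotient, and so would have rank at least two.
Hence the representation is absolutely irreducible. By Burnside's theorem its
image is $M_m(\F_2)$.
\end{proof}

\section{When the conjugates of an involution commute}

For a ring $B$ and $n\geq3$, the {\bf Steinberg group} $\St_n(B)$ has generators
$x_{ij}(b)$, where $1\leq i\neq j\leq n$ and $b\in B$, and relations
\begin{gather*}
x_{ij}(b)x_{ij}(b')=x_{ij}(b+b'),\qquad
[x_{ij}(b),x_{jk}(b')]=x_{ik}(bb')\quad(i\neq k),\\
[x_{ij}(b),x_{kl}(b')]=1\quad(j\neq k,\ i\neq l).
\end{gather*}
It maps onto the group $E_n(B)$ generated by the elementary matrices, with kernel
$K_2(n,B)$. The rows of an element of $\St_n(B)$ are those of its image. A row
$f=(f_1,\dots,f_n)$ is {\bf unimodular} if $\sum f_iB=B$. The standard basis rows
are denoted $\eps_i$.

If $B$ is a finitely presented ring, then $\St_4(B)$ is a finitely presented
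group \cite{KM}. If $B$ is finite, it has stable rank one, and the stability
theorems of algebraic $K$-theory give:

\begin{enumerate}
\item[(S1)] $E_n(B)$ is transitive on unimodular rows for $n\geq2$ (\cite{Ba},
Ch.~V);
\item[(S2)] $GL_3(B)\cap E_4(B)=E_3(B)$ (\cite{Ba}, \cite{Va});
\item[(S3)] $K_2(3,B)\to K_2(4,B)$ is onto (\cite{De}, \cite{ST}).
\end{enumerate}

We place the groups of degree $3$ on the indices $2,3,4$. Let $C(B)$ be the
subgroup of $\St_4(B)$ generated by all $x_{ij}(b)$ with $i\neq1$.

\begin{lem}\label{stab}
Let $B$ be a finite ring. Then $\St_4(B)$ is finite, and each of its elements
with first row $\eps_1$ lies in $C(B)$.
\end{lem}

\begin{proof}
Let $g$ have first row $\eps_1$. After left multiplication by elements
$x_{i1}(b)$, its matrix lies in $GL_3(B)$, hence in $E_3(B)$ by (S2). So
$g\in C(B)K_2(4,B)$, and this equals $C(B)$ by (S3).

The image of $K_2(3,B)$ in $\St_4(B)$ is central (\cite{Mi}, proof of
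Theorem~5.1). So by (S3) the centre of the perfect group $\St_4(B)$ has finite
index, and the group is finite by Schur's theorem.
\end{proof}

\begin{lem}\label{factor}
Let $\rho$ be a homomorphism from $\St_4(A)$ under which each subgroup
$x_{ij}(A)$ has finite image. Then $\rho$ factors through $\St_4(B)$ for some
finite quotient ring $B$ of $A$.
\end{lem}

\begin{proof}
Put $I_{ij}=\{b\in A\mid\rho(x_{ij}(b))=1\}$, an additive subgroup of finite
index. The commutator relations give $I_{ij}A\subseteq I_{ik}$ and
$AI_{ij}\subseteq I_{kj}$ for distinct $i,j,k$. So all the $I_{ij}$ are equal to
one two-sided ideal $I$, and we take $B=A/I$.
\end{proof}

We can now define our group. Write $a^g=g^{-1}ag$. For $\gamma\in\{s,u,v\}$
choose, by Whitehead's lemma, an element $h_\gamma\in\St_4(A)$ with matrix
$\operatorname{diag}(\gamma,\gamma^{-1},1,1)$. Let $\Gamma_0$ be obtained from
$\St_4(A)$ by adjoining a generator $a$ and the relations
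\begin{gather}
a^2=1,\qquad [a,C(A)]=1,\qquad [a,h_s]=[a,h_u]=[a,h_v]=1,\label{r1}\\
[a,\,a^{x_{12}(1)}]=1,\label{r2}\\
a\cdot a^{x_{13}(e)}\cdot a^{x_{14}(e)}\cdot a^{x_{13}(e)x_{14}(e)}=1.\label{r3}
\end{gather}
For $i\neq1$ and $j\neq i$ there is an index $k\notin\{1,i,j\}$, and
$x_{ij}(bb')=[x_{ik}(b),x_{kj}(b')]$. Hence $C(A)$ is generated by the finitely
many $x_{ij}(b)$ with $i\neq1$ and $b\in\{1,s^{\pm1},u^{\pm1},v^{\pm1}\}$. It
follows that $\Gamma_0$ is finitely presented.

\begin{prop}\label{commute}
In every finite quotient of $\Gamma_0$, the conjugates of $a$ commute with one
another.
\end{prop}

\begin{proof}
We work in a fixed finite quotient. By Lemma \ref{factor}, $\St_4(A)$ maps to it
through $\St_4(B)$, with $B$ a finite quotient of $A$. We may assume $B\neq0$.
The normal closure of $a$ is generated by the elements $a^g$ with $g\in\St_4(B)$,
so it is enough to show that $a$ commutes with each of them.

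By \eqref{r1} and Lemma \ref{stab}, $a^g$ depends only on the first row $f$ of
$g$. We denote it by $a_f$. By (S1), $a_f$ is defined for every unimodular row
$f\in B^4$, and $(a_f)^g=a_{fg}$. For $\gamma\in\{s,u,v\}$ the first row of
$h_\gamma g$ is $\gamma f$. So \eqref{r1} gives
\begin{equation}\label{scale}
a_{\gamma f}=a_f
\end{equation}
for these $\gamma$ and all $f$, and then for all $\gamma\in\Phi$.

\medskip

{\bf Claim:} \ If $f_1B+f_2B=B$ and $b=\gamma e$ with $\gamma\in\Phi$, then
\begin{equation}\label{four}
a_f\cdot a_{f+b\eps_3}\cdot a_{f+b\eps_4}\cdot a_{f+b\eps_3+b\eps_4}=1 .
\end{equation}

\medskip

By (S1) there is $g_0\in\St_4(B)$ whose matrix lies in the upper left copy of
$E_2(B)$ and has first row $(f_1,f_2,0,0)$. Then $g=x_{13}(f_3)x_{14}(f_4)g_0$
has first row $f$, third row $\eps_3$ and fourth row $\eps_4$. Conjugating
\eqref{r3} by $g$ gives \eqref{four} for $b=e$. For general $\gamma$, apply this
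case to $\gamma^{-1}f$ and use \eqref{scale}. This proves the claim.

Let $J$ be the Jacobson radical of $B$, and attach to each unimodular row the
right ideal
$$
\mathfrak r(f)=f_2B+f_3B+f_4B+J .
$$
Suppose that $[a,a_f]\neq1$ for some $f$, and choose such an $f$ with
$\mathfrak r(f)$ maximal. We are free to replace $f$ by $fg$ with $g\in C(B)$,
because $g$ commutes with $a$ and $\mathfrak r(fg)=\mathfrak r(f)$.

Assume first that $\mathfrak r(f)=B$. By Nakayama's lemma $(f_2,f_3,f_4)$ is
unimodular, so by (S1) we may take it to be $(1,0,0)$. Applying $x_{21}(1+f_1)$,
we may take $f=(1,1,0,0)$. This contradicts \eqref{r2}.

So $\mathfrak r(f)\neq B$. The ring $B/J$ is a product of rings $M_n(\F_q)$, and
$E_3(B)$ maps onto the product of the corresponding groups $SL_{3n}(\F_q)$. Any
$n\times3n$ matrix can be multiplied on the right by an element of
$SL_{3n}(\F_q)$ so that its last $2n$ columns vanish. We may therefore assume
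$f_3,f_4\in J$, and then $f_1B+f_2B=B$ by Nakayama's lemma.

By Corollary \ref{dense}, some $b=\gamma e$ lies outside $\mathfrak r(f)$. Each
of the last three rows $f'$ in \eqref{four} has
$\mathfrak r(f')=\mathfrak r(f)+bB$, which is strictly larger than
$\mathfrak r(f)$. So $a$ commutes with the last three factors of \eqref{four}. It
then commutes with $a_f$, a contradiction.
\end{proof}

\begin{cor}\label{fab}
Every representation $\rho:\Gamma_0\to GL_n(\C)$ has finite image. In particular,
$\Gamma_0$ is FAb.
\end{cor}

\begin{proof}
By Mal'cev's theorem $\rho(\Gamma_0)$ is residually finite. So by Proposition
\ref{commute} the normal closure of $\rho(a)$ is an elementary abelian $2$-group.
The same holds for each $\rho(x_{ij}(A))$. Elementary abelian $2$-subgroups of
$GL_n(\C)$ are finite. Hence the normal closure of $\rho(a)$ is finite, and
$\rho(\St_4(A))$ is finite by Lemmas \ref{factor} and \ref{stab}. The product of
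these two groups is $\rho(\Gamma_0)$.

If a finite index subgroup of $\Gamma_0$ mapped onto $\Z$, it would have a
one-dimensional representation with infinite image. The induced representation of
$\Gamma_0$ would also have infinite image.
\end{proof}

\section{Fibre products give residually finite extensions}

This section is independent of the previous two. We use freely that property
$(T)$ passes to quotients and to extensions, and that for a countable group it is
equivalent to the existence of a fixed point in every isometric action on a
Hilbert space (cf. \cite{BHV}).

Let $R$ be a group and $F_n$ the free group on $y_1,\dots,y_n$. In describing an
automorphism of $R*F_n$, we omit the elements of $R$ and the letters $y_i$ that
it fixes. Let $K_n(R)\leq\Aut(R*F_n)$ be generated by $\Aut(F_n)$ and the
automorphisms
$$
\lambda_{i,r}:\ y_i\mapsto ry_i\qquad(1\leq i\leq n,\ r\in R).
$$
By {\bf Nielsen generators} we mean the transvections $y_i\mapsto y_j^{\pm1}y_i$
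and $y_i\mapsto y_iy_j^{\pm1}$, and the inversions $y_i\mapsto y_i^{-1}$.

The transvections generate a subgroup of index two in $\Aut(F_n)$. It is proved
in \cite{KKN} that for large $n$ this subgroup has $(T)$, and that its Kazhdan
constant with respect to the transvections is at least a constant times
$n^{-1/2}$. We only need the lower bound $1/n$. It implies, for large $n$:

\medskip

$(*)$ \ If $\Aut(F_n)$ acts isometrically on a Hilbert space, and each Nielsen
generator moves a point $\eta$ by at most $\delta$, then $\Aut(F_n)$ fixes a
point within $2n\delta$ of $\eta$.

\medskip

\noindent Indeed, the subgroup of index two fixes a point within $n\delta$ of
$\eta$, and we take the midpoint of this point and its image under an inversion.

\begin{prop}\label{T}
If $R$ is finitely generated, then $K_n(R)$ has property $(T)$ for arbitrarily
large $n$.
\end{prop}

\begin{proof}
Let $r_1,\dots,r_k$ generate $R$. Take $n=2k\ell$, with $\ell$ so large that
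$(*)$ holds and $2n\cdot2^{3-\ell/2}\leq1/4$. Split $\{1,\dots,n\}$ into $k\ell$
disjoint ordered pairs, and divide these into families $P_1,\dots,P_k$ of $\ell$
pairs each. For $p=(i,j)\in P_\mu$ define
$$
\sigma_p:\ y_i\mapsto r_\mu y_j,\quad y_j\mapsto r_\mu^{-1}y_i;\qquad\quad
\theta_p:\ y_i\mapsto r_\mu^{-1}y_i,\quad y_j\mapsto r_\mu y_j .
$$
Thus $\sigma_p$ is the composite of $\theta_p$ with a transposition. The
$\sigma_p$ are commuting involutions. Those with $p\in P_\mu$ generate a group
$V_\mu\cong(\Z/2)^\ell$, and we put $V=V_1\times\dots\times V_k$. We need two
facts.

(i) \emph{$V$ and $\Aut(F_n)$ generate $K_n(R)$.} Let $p=(i,j)\in P_\mu$, let
$m\neq i,j$, and let $\beta$ be $y_m\mapsto y_jy_m$. Then
$\beta^{-1}\theta_p\beta=\theta_p\lambda_{m,r_\mu}$, and (i) follows.

(ii) \emph{The non-trivial elements of $V_\mu$ lie in one double coset of
$\Aut(F_n)$.} Let $\emptyset\neq P\subseteq P_\mu$ and $p_0=(i_0,j_0)\in P$. Let
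$\beta$ send $y_i\mapsto y_{i_0}y_i$ and $y_j\mapsto y_{j_0}y_j$ for every
$(i,j)\in P\setminus\{p_0\}$. Then
$\beta^{-1}\theta_{p_0}\beta=\prod_{p\in P}\theta_p$, which differs from
$\prod_{p\in P}\sigma_p$ by a permutation of the letters. Moreover, the
$\theta_p$ with $p\in P_\mu$ are conjugate under such permutations. This gives
(ii).

Now let $K_n(R)$ act isometrically on a Hilbert space, and let $\xi$ be a fixed
point of $\Aut(F_n)$. By (ii), all non-trivial elements of $V_\mu$ move $\xi$ by
the same distance $d_\mu$. Put $d=d(\xi)=\max_\mu d_\mu$.

For $U\leq V$ let $\pi_U$ denote averaging over $U$. These maps commute and do
not increase distances. The points $g\xi$, $g\in V_\mu$, have the same mutual
distances as an orthonormal family scaled by $d_\mu/\sqrt2$. So if $U$ has index
at most $4$ in $V_\mu$, then
\begin{equation}\label{simplex}
\|\pi_U\xi-\pi_{V_\mu}\xi\|
=\frac{d_\mu}{\sqrt2}\Big(\frac1{|U|}-\frac1{|V_\mu|}\Big)^{1/2}
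\leq2^{1-\ell/2}d .
\end{equation}

Let $\eta=\pi_V\xi$, so that $\|\eta-\xi\|\leq kd$. A Nielsen generator $\nu$
involves at most two letters. Let $U=U_1\times\dots\times U_k$ be generated by
the $\sigma_p$ which involve neither of them. Then $\nu$ commutes with $U$ and
fixes $\xi$, so it fixes $\pi_U\xi$. Each $U_\mu$ has index at most $4$ in
$V_\mu$, and at most two of them are proper subgroups. Changing one factor at a
time and using \eqref{simplex}, we get
$$
\|\pi_U\xi-\eta\|\leq\sum_\mu\|\pi_{U_\mu}\xi-\pi_{V_\mu}\xi\|\leq2^{2-\ell/2}d .
$$
Hence $\nu$ moves $\eta$ by at most $2^{3-\ell/2}d$.

By $(*)$, $\Aut(F_n)$ fixes a point $\xi'$ with $\|\xi'-\eta\|\leq d/4$. Since
$V$ fixes $\eta$, we obtain
$$
d(\xi')\leq d(\xi)/2,\qquad\|\xi'-\xi\|\leq(k+1)\,d(\xi).
$$
Iterating gives a Cauchy sequence. Its limit is fixed by $\Aut(F_n)$ and by $V$,
hence by $K_n(R)$, in view of (i).
\end{proof}

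We recall three results about a finitely presented group $Q$, and one about
free products.

\begin{enumerate}
\item[(Q1)] $Q$ is the quotient of a torsion-free hyperbolic group by a normal
subgroup with property $(T)$ \cite{OW}.

\item[(Q2)] $Q$ is the quotient of a torsion-free residually finite hyperbolic
group by a finitely generated normal subgroup \cite{Wi}.

\item[(Q3)] Suppose $Q$ is of type $F_3$. If two finitely presented groups map
onto $Q$ and one of the kernels is finitely generated, then their fibre product
over $Q$ is finitely presented (\cite{BBMS}, \cite{BHMS}).

\item[(O)] Let $R$ be finitely generated, freely indecomposable and not cyclic.
Let $W=R*F_n$ with $n\geq2$, and let $\psi:\Out(W)\to\Out(R)$ be the natural map.
Then $\Out(W)$ acts on a contractible simplicial complex, the spine of outer
space, with finitely many orbits of simplices. Each simplex stabilizer has a
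finite index subgroup $R^{j-1}\rtimes\Aut(R)$, for some $j\geq1$. Here $\Aut(R)$
acts diagonally, and $\psi$ restricts to the obvious map (\cite{GL}, \S\S4--5).
\end{enumerate}

The map $\psi$ is defined by restriction. This makes sense because every
automorphism of $W$ takes $R$ to a conjugate, and $R$ is its own normalizer.

\begin{prop}\label{rips}
For every finitely presented group $Q$ there is an exact sequence
$$
1\rightarrow K\rightarrow G\rightarrow Q\rightarrow1
$$
in which $K$ has property $(T)$ and $G$ is finitely presented and residually
finite.
\end{prop}

\begin{proof}
By (Q1), and since $(T)$ passes to extensions, we may assume that $Q$ is
hyperbolic, hence of type $F_3$. We may also assume that $Q$ is not residually
finite, as otherwise $G=Q$ will do.

Write $Q=H/N$ as in (Q2). Then $N\neq1$ and $H$ is not cyclic. The centralizer of
$N$ in $H$ is a cyclic normal subgroup, so it is trivial. Form the fibre product
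$$
L=H\times_QH,\qquad R=N\times N\vartriangleleft L .
$$
The group $L$ is residually finite, and it is finitely presented by (Q3). The
subgroup $R$ has trivial centralizer in $L$, so we may regard $L$ as a subgroup
of $\Aut(R)$ and $Q=L/R$ as a subgroup of $\Out(R)$. Being a direct product of
two infinite groups, $R$ is freely indecomposable and not cyclic.

Choose $n$ as in Proposition \ref{T}, let $W$ and $\psi$ be as in (O), and put
$$
G=\psi^{-1}(Q),\qquad K=\ker\psi .
$$
As $\psi$ is onto, $G/K\cong Q$.

\emph{$K$ has $(T)$.} By the theorem of Fouxe-Rabinovitch (cf. \cite{Gi}),
$\Aut(W)$ is generated by $\Aut(R)$, by $K_n(R)$, and by the automorphisms which
conjugate $R$ by a letter $y_i$ and fix $F_n$. Modulo inner automorphisms, the
last of these lie in $\Aut(F_n)$. Also, $\Aut(R)$ normalizes $K_n(R)$. So every
outer class is represented by some $\kappa\phi$, with $\kappa\in K_n(R)$ and
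$\phi\in\Aut(R)$. If the class lies in $K$, then $\phi$ is conjugation of $R$ by
some $r\in R$. In that case $\phi$ has the same outer class as the element of
$K_n(R)$ which conjugates every $y_i$ by $r^{-1}$. Thus $K$ is the image of
$K_n(R)$, and has $(T)$.

\emph{$G$ is finitely presented.} Let $G$ act on the complex in (O). Every
simplex stabilizer in $\Out(W)$ maps onto $\Out(R)$. So $K$, and hence $G$, has
the same orbits as $\Out(W)$. A simplex stabilizer in $G$ has a finite index
subgroup
$$
R^{j-1}\rtimes L\ \cong\ L\times_Q\dots\times_QL\qquad(j\text{ factors}),
$$
which is finitely presented by (Q3) and induction on $j$. A group acting on a
simply connected complex with finitely many orbits of cells and finitely
presented stabilizers is finitely presented \cite{Bw}.

\emph{$G$ is residually finite.} Let $\tilde G$ be the group of automorphisms
$\alpha$ of $W$ which preserve $R$ and act on it as an element $l_\alpha$ of $L$.
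Writing $\ad$ for conjugation, we have $G=\tilde G/\ad(R)$. The automorphisms
$\ad(l_\alpha)$ of $L$ and $\alpha$ of $W$ agree on $R$. So they define an
automorphism $\tilde\alpha$ of $L*_RW=L*F_n$, and $\alpha\mapsto\tilde\alpha$ is
a homomorphism. Put
$$
\alpha^*=\ad(l_\alpha)^{-1}\tilde\alpha\in\Aut(L*F_n).
$$
This automorphism fixes $L$ pointwise, so it commutes with $\ad(L)$. Hence
$$
(\alpha\beta)^*=\ad(l_\beta)^{-1}\alpha^*\tilde\beta=\alpha^*\beta^* .
$$
If $\alpha^*=1$, then $l_\alpha y_1l_\alpha^{-1}\in W$. This forces
$l_\alpha\in R$, and so $\alpha\in\ad(R)$. Conversely, $\alpha^*=1$ for
$\alpha\in\ad(R)$. Therefore $G$ embeds in $\Aut(L*F_n)$. The group $L*F_n$ is
finitely generated and residually finite, so its automorphism group is residually
finite \cite{B1}.
\end{proof}

\section{The main result}

It remains to find finite actions of $\Gamma_0$ which do not expand. This is
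where the rank of $e$ matters.

\begin{thm}\label{main}
The finitely presented FAb group $\Gamma_0$ does not have property $(\tau)$.
\end{thm}

\begin{proof}
Fix $m\geq1$, and let $A$ act on $M=\F_2^{\,m}$ as in Lemma \ref{models}. Then
$\St_4(A)$ acts on the columns $z\in M^4$ through
$E_4(M_m(\F_2))=SL_{4m}(\F_2)$. Put
$$
\Omega=(M^4\setminus\{0\})\times\F_2 .
$$
Let $\St_4(A)$ act on the first factor only, and define
$$
a(z,\beta)=(z,\ \beta+\chi(z_1)),
$$
where $\chi:M\to\F_2$ is the indicator function of $\{0\}$. For $g\in\St_4(A)$,
the permutation $a^g$ fixes $z$ and adds $\chi((gz)_1)$ to $\beta$.

We check the relations. The permutations $a^g$ are commuting involutions. The
group $C(A)$ does not change $z_1$, and $h_\gamma$ multiplies it by an invertible
matrix. So \eqref{r1} and \eqref{r2} hold. Relation \eqref{r3} says that
$$
\chi(z_1)+\chi(z_1+ez_3)+\chi(z_1+ez_4)+\chi(z_1+ez_3+ez_4)=0 .
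$$
Since $eM$ has only two elements, one of $ez_3$, $ez_4$, $ez_3+ez_4$ is zero. In
each case the four terms cancel in pairs.

Thus $\Gamma_0$ acts on $\Omega$. The action is transitive, because $\St_4(A)$ is
transitive on each of the two sheets and $a$ moves some point from one to the
other. The sheet $Y=\{\beta=0\}$ is half of $\Omega$, it is invariant under
$\St_4(A)$, and
$$
\frac{|aY\setminus Y|}{|Y|}=\frac{2^{3m}-1}{2^{4m}-1}<2^{-m}.
$$
Let $S$ consist of $a$ and a finite generating set of $\St_4(A)$. As $m$ is
arbitrary, no constant $c>0$ works for $S$.
\end{proof}

The theorem of the introduction now follows. Part (a) is Theorem \ref{main}
together with Corollary \ref{fab}.

For (b) and (c), apply (Q1) and Proposition \ref{rips}, respectively, to
$Q=\Gamma_0$. Each gives a finitely presented group $G$ of the required kind,
with a normal subgroup $K$ which has $(T)$ and satisfies $G/K\cong\Gamma_0$. The
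group $G$ acts on the sets $\Omega$ through $\Gamma_0$, so it does not have
$(\tau)$. Let $\Lambda$ have finite index in $G$. A homomorphism $\Lambda\to\Z$
vanishes on $\Lambda\cap K$, since this group has $(T)$. It therefore factors
through a finite index subgroup of $\Gamma_0$, and is trivial by Corollary
\ref{fab}. So $G$ is FAb.

\section{Remarks on covering spaces and linear groups}

\begin{remark}
Let $X$ be a closed Riemannian manifold. The group $\pi_1(X)$ is FAb exactly when
every finite cover of $X$ has first Betti number zero. It has $(\tau)$ exactly
when the first positive Laplace eigenvalue $\lambda_1$ is bounded away from zero
on the connected finite covers (\cite{Br}; \cite{L1}, Ch.~4).

Every finitely presented group is the fundamental group of a closed manifold of
any given dimension $d\geq4$. So in each such dimension there is a closed
manifold, with residually finite fundamental group, whose finite covers all have
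$b_1=0$ while $\inf\lambda_1=0$. The bound on $d$ is sharp. By geometrization and
Agol's theorem \cite{Ag}, a closed manifold of dimension at most $3$ with
infinite fundamental group has a finite cover with $b_1>0$.
\end{remark}

\begin{remark}
Parts (a), (b) and (c) were obtained from three different groups, and we do not
claim that one group has all three properties. Nor does the method give a linear
example, since the groups $\psi^{-1}(Q)$ of \S3 contain $\Aut(F_n)$, which is not
linear for $n\geq3$ \cite{FP}. Whether a finitely presented linear FAb group must
have $(\tau)$ is not decided here.
\end{remark}

\end{document}
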